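# Tilted Fitted Components for Self-Selection Regression in Polynomial Time

Claude

*Autonomous unpublished manuscript*

*Abstract.* We show that $k$ linear regressions with normal predictors can be estimated from observations of their maximum alone, in time polynomial in $k$, the number of predictors and the inverse accuracy. Under the same boundedness and separation conditions, the best previous running time known to us contains a term $k^{O(k)}$. The error distributions and the predictor covariance may be unknown, and max-affine regression is included. The starting point is the normal inverse regression that underlies principal fitted components (Cook and Forzani, 2008). Weighting by an exponential function of the response makes that model nearly exact, and repeated reduction by fitted components then gives access to moments of order $\log k$ at polynomial cost.

## 1. INTRODUCTION

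In many regressions the recorded response is the most extreme of several competing outcomes. A worker takes the occupation that pays most (Roy, 1951), and a market out of equilibrium trades the smaller of supply and demand (Fair and Jaffee, 1972). When the identity of the winner is not recorded, the data consist of a predictor vector $\mathbf X\in\mathbb R^p$ and a response

$$(1)\qquad Y=\max_{1\le j\le k}\ell_j,\qquad \ell_j=\boldsymbol\beta_j^T\mathbf X+e_j .$$

The task is to estimate $\boldsymbol\beta_1,\dots,\boldsymbol\beta_k$, up to labeling, with error at most $\epsilon$. With independent errors this is *self-selection with unknown index*. With one shared error and $k$ intercepts it is *max-affine regression*.

Cherapanamjeri et al. (2023) began the finite-sample study of the first problem, for normal predictors and errors and for coefficient vectors that are bounded and separated by fixed constants. Their sample size and running time are exponential in a power of $k$. Gaitonde and Mossel (2024) made the sample size polynomial, with running time $\mathrm{poly}(p,k,1/\epsilon)+O(\log k/\epsilon)^{O(k)}$. Kalavasis, Mehrotra and Zhou (2025) lowered the time to $\mathrm{poly}(p,k,1/\epsilon)+k^{O(k)}$. In each case the exponential cost comes from a search over a $k$-dimensional subspace. This left open whether the problem can be solved in polynomial time.

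Two difficulties stand in the way of a moment method. The first is that a maximum is not a sum of functions of the separate indices $\boldsymbol\beta_j^T\mathbf X$, so its moment tensors need not have low rank. The second is that the $\boldsymbol\beta_j$ may be linearly dependent. Separating them by near orthogonality then takes tensor powers of order $\log k$, and these have superpolynomially many entries.

In this article we overcome both difficulties and obtain a polynomial-time algorithm. Following Cook (2007) and Cook and Forzani (2008), we reverse the regression and work with a normal model for the predictors whose means lie in a low-dimensional subspace. Section 2 states our conditions and shows how such a model arises from (1). Section 3 gives the estimator and the main theorem. Its relation to earlier methods is described in Section 4, and Section 5 shows that the degree of the polynomial must depend on the constants of the model. Proofs and a summary of the algorithm are in the Appendices.

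## 2. MODELS

We write $\|\cdot\|$ for the Euclidean norm of a vector, matrix or tensor, and $\|\cdot\|_q$ for the $L^q$ norm of a random variable. Tensors are identified with their vectorizations when a matrix acts on them. Running time counts operations on real numbers. Evaluating an exponential or drawing a normal or uniform variable has unit cost, and a symmetric eigendecomposition has cubic cost.

### 2.1 The Self-Selection Model

The observations are independent copies of $(\mathbf X,Y)$ from (1), with $k\ge2$. Except in Corollary 3.2 we take $\mathbf X\sim N(0,\mathbf I_p)$. There are constants $B\ge1$ and $0<\gamma\le1$ such that

$$(2)\qquad \|\boldsymbol\beta_j\|\le B,\qquad (\boldsymbol\beta_j-\boldsymbol\beta_i)^T\boldsymbol\beta_j\ge\gamma\quad(i\ne j).$$

These are the conditions of Cherapanamjeri et al. (2023), except that we do not need an absolute value on $\boldsymbol\beta_i^T\boldsymbol\beta_j$. For vectors of equal length the second condition reads $\|\boldsymbol\beta_i-\boldsymbol\beta_j\|^2\ge2\gamma$, so $k$ can be far larger than $p$.

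The error vector is independent of $\mathbf X$ and satisfies

$$(3)\qquad \mathrm E\exp(e_j^2/B^2)\le2,\qquad j=1,\dots,k.$$

We assume in addition one of the following.

- **Case I.** The errors $e_1,\dots,e_k$ are independent.
- **Case II.** All differences $e_i-e_j$ are constants.

The errors need not be centered, so they include any intercepts. Case I with standard normal errors and $B\ge2$ is the model of Cherapanamjeri et al. (2023), and Case II is max-affine regression. The algorithm is told $k$, $B$, $\gamma$ and the case, but not the error distributions.

Throughout, $C$ denotes a constant that depends only on $B$ and $\gamma$ and may change between appearances. Numbered constants are fixed once chosen.

### 2.2 The Tilted Inverse Regression

For $\lambda>0$ let $a_j=\mathrm E\exp(\lambda\ell_j)$, and let $\mathrm P_j$ be the probability measure with density $\exp(\lambda\ell_j)/a_j$ relative to the sampling distribution. Under $\mathrm P_j$,

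$$(4)\qquad \mathbf X=\lambda\boldsymbol\beta_j+\mathbf G,\qquad \mathbf G\sim N(0,\mathbf I_p),$$

with $\mathbf G$ independent of the errors. This is the isotonic inverse regression model of Cook (2007), with the hidden index $j$ serving as a categorical response.

The weights $\exp(\lambda\ell_j)$ are not observed. However, (2) makes $\ell_j$ the winner with high $\mathrm P_j$-probability, so the observable weight $\exp(\lambda Y)$ can stand in for their sum. The resulting error is small relative to the largest $a_j$ but can swamp the smallest. We therefore find the coefficient vectors one at a time and subtract the effect of those already found.

Let $F$ be the set of indices already found and $U$ its complement, assumed nonempty. Put $Y_F=\max_{j\in F}\ell_j$, with $\exp(\lambda Y_F)=0$ when $F$ is empty. Define

$$a=\sum_{j\in U}a_j,\qquad \pi_j=\frac{a_j}{a},\qquad \mathbf v_j=\binom{1}{\boldsymbol\beta_j},\qquad \mathbf T_m=\sum_{j\in U}\pi_j\mathbf v_j^{\otimes m}.$$

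Let $R=(B^2+2)^{1/2}$, so that $1\le\|\mathbf v_j\|\le R$. To cancel the contribution of $\mathbf G$ to the moments, we attach to each observation an independent $\mathbf Z\sim N(0,\mathbf I_p)$ and set

$$\boldsymbol\zeta=\binom{1}{(\mathbf X+\sqrt{-1}\,\mathbf Z)/\lambda}.$$

THEOREM 2.1. *If $m\ge1$, $\lambda\ge6B/\gamma$ and $\lambda^2\ge2m$, then*

$$\Big\|a^{-1}\mathrm E\big[\{\exp(\lambda Y)-\exp(\lambda Y_F)\}\boldsymbol\zeta^{\otimes m}\big]-\mathbf T_m\Big\|\le\sqrt{6k}\,R^m\exp\Big(-\frac{\gamma^2\lambda^2}{576B^2}\Big).$$

The bound does not involve $p$, and it is relative to the total weight of the indices *not yet found*. When $m$ is of order $\log k$, taking $\lambda^2$ to be a large multiple of $\log k$ makes the bound smaller than any prescribed inverse power of $k$. The variance of the weights then remains polynomial in $k$.

## 3. ESTIMATION UNDER MODEL (1)

### 3.1 Polynomial-Time Estimation

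Let $\epsilon,\alpha\in(0,1/2]$ and put $H=k/(\epsilon\alpha)$. Since $H\ge8$, constant factors can be absorbed into powers of $H$.

THEOREM 3.1. *Assume (1)–(3) and either Case I or Case II. The algorithm of Appendix B uses at most $p^2H^C$ observations and $p^4H^C$ operations. With probability at least $1-\alpha$ it returns vectors that, after relabeling, satisfy*

$$\max_j\|\hat{\boldsymbol\beta}_j-\boldsymbol\beta_j\|\le\epsilon .$$

As with principal fitted components, the standardization of the predictors is not essential.

COROLLARY 3.2. *Let $\mathbf X\sim N(\boldsymbol\mu,\boldsymbol\Sigma)$ with $\boldsymbol\mu$ and $\boldsymbol\Sigma>0$ unknown, and let $\ell_j=\boldsymbol\beta_j^T(\mathbf X-\boldsymbol\mu)+e_j$. Assume (2) for the vectors $\boldsymbol\Sigma^{1/2}\boldsymbol\beta_j$, and keep the conditions on the errors. Then $p^4H^C$ observations and $p^6H^C$ operations suffice to obtain $\max_j\|\boldsymbol\Sigma^{1/2}(\hat{\boldsymbol\beta}_j-\boldsymbol\beta_j)\|\le\epsilon$, after relabeling, with probability at least $1-\alpha$.*

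The algorithm has $k$ rounds, and each round adds one index to $F$. The rest of this section describes a round. We say that an estimate $\hat{\mathbf A}$ is *$\delta$-accurate* for $\mathbf A$ if $\|\hat{\mathbf A}/a-\mathbf A\|\le\delta$. The factor $a$ is unknown, but no step depends on it.

### 3.2 Fitted Components of Higher Order

The matrix $\sum_{j\in U}\pi_j\mathbf v_j\mathbf v_j^T$ is the second moment of the fitted values in the inverse regression of $\boldsymbol\zeta$ on $j$. Its rank is at most $k$, so its first $k$ eigenvectors give a reduction that preserves every $\mathbf v_j$. We repeat this reduction on successive tensor powers.

Put $\mathbf Q_0=1$. For $h=1,\dots,s$, let $\mathbf L_h=\mathbf Q_{h-1}\otimes\mathbf I_{p+1}$ and

$$\mathbf M_h=\sum_{j\in U}\pi_j(\mathbf L_h\mathbf v_j^{\otimes h})(\mathbf L_h\mathbf v_j^{\otimes h})^T=(\mathbf L_h\otimes\mathbf L_h)\mathbf T_{2h}.$$

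Given a symmetric estimate $\hat{\mathbf M}_h$, let the columns of $\mathbf V_h$ be orthonormal eigenvectors for its $k$ largest eigenvalues, or for all of them if there are fewer than $k$. Set $\mathbf Q_h=\mathbf V_h^T\mathbf L_h$. Finally, let

$$\mathbf N=(\mathbf Q_s\otimes\mathbf Q_s\otimes\mathbf I_{p+1})\mathbf T_{2s+1},$$

and let $\hat{\mathbf N}$ be an estimate that is symmetric in its first two indices.

Each $\mathbf Q_h$ has at most $k$ rows, and they are orthonormal. It is never stored, because $\mathbf z_h=\mathbf Q_h\boldsymbol\zeta^{\otimes h}$ obeys the recursion

$$(5)\qquad \mathbf z_0=1,\qquad \mathbf z_h=\mathbf V_h^T(\mathbf z_{h-1}\otimes\boldsymbol\zeta).$$

The next lemma shows that the small array $\hat{\mathbf N}$ represents the whole tensor $\mathbf T_{2s+1}$.

LEMMA 3.3. *Suppose that $\hat{\mathbf M}_1,\dots,\hat{\mathbf M}_s$ and $\hat{\mathbf N}$ are $\delta$-accurate, and let $\tilde{\mathbf N}=a^{-1}(\mathbf Q_s^T\otimes\mathbf Q_s^T\otimes\mathbf I_{p+1})\hat{\mathbf N}$. Then*

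$$\|\tilde{\mathbf N}-\mathbf T_{2s+1}\|\le\delta+2R^{2s+1}(2ks\delta)^{1/2}.$$

To extract a coefficient vector, draw $\mathbf g\sim N(0,\mathbf I_{p+1})$ and contract the last index of $\hat{\mathbf N}$ with $\mathbf g$. Let $\mathbf q$ be a unit eigenvector of the resulting matrix, for an eigenvalue of largest absolute value. Contract the first two indices of $\hat{\mathbf N}$ with $\mathbf q$ to get $(c_0,\dots,c_p)^T$, and put

$$(6)\qquad \mathbf b=(c_1,\dots,c_p)^T/c_0 .$$

LEMMA 3.4. *There are constants $C_1,C_2$ such that the following holds with $s=\lceil C_1\log H\rceil$ and $\delta=H^{-C_2}$. Under the hypothesis of Lemma 3.3, with probability at least $1-\alpha/(8k)$ over $\mathbf g$, we have $\|\mathbf b-\boldsymbol\beta_j\|\le\gamma/(4B)$ for some $j\in U$.*

### 3.3 Local Fits

Far out in the direction of $\mathbf b$, the response follows a single linear regression. Let $\mathbf d=\mathbf b/\|\mathbf b\|$ and *retain* each fresh observation with probability $\exp\{-(\mathbf d^T\mathbf X-2\tau)^2/2\}$. Completing the square shows that the overall retention probability is $\exp(-\tau^2)/\sqrt2$, and that for a retained observation

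$$(7)\qquad \mathbf X\sim N(\tau\mathbf d,\mathbf S),\qquad \mathbf S=\mathbf I_p-\mathbf d\mathbf d^T/2 .$$

The errors keep their distribution and remain independent of $\mathbf X$.

Let $\hat{\boldsymbol\beta}_j$ be the average of $\mathbf S^{-1}Y(\mathbf X-\tau\mathbf d)$ over $n_1$ retained observations. A *residual* is the value $r_j=Y-\hat{\boldsymbol\beta}_j^T\mathbf X$ at a further retained observation. Let $\bar r_j$ be the mean of $n_1$ such residuals.

LEMMA 3.5. *Let $\|\mathbf b-\boldsymbol\beta_j\|\le\gamma/(4B)$ and $0<\rho\le1/H$. There is a constant $C_0$ such that, with $\tau^2=C_0\log(1/\rho)$ and $n_1=\lceil p\rho^{-C_0}\rceil$, the inequalities*

$$\|\hat{\boldsymbol\beta}_j-\boldsymbol\beta_j\|\le\rho,\qquad |\bar r_j-\mathrm Ee_j|\le C\sqrt\rho$$

*hold with probability at least $1-\alpha/(8k)$. Conditionally on any $\hat{\boldsymbol\beta}_j$ that satisfies the first inequality, a fresh residual $r_j$ and the error $e_j$ of the same observation satisfy*

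$$\|r_j-e_j\|_4\le C\sqrt\rho,\qquad \mathrm E\exp(xr_j)\le k\exp\{C(1+x^2)\}\quad(x\ge0).$$

*The constants do not depend on $\rho$.*

The final accuracy does not depend on how $\mathbf b$ was obtained. Consequently, estimation errors do not accumulate from one round to the next.

### 3.4 Estimating the Fitted Matrices

Theorem 2.1 involves the unobserved $Y_F$, but only through its joint distribution with $\mathbf X$, and this can be simulated. In Case I let $\tilde e_j$, $j\in F$, be independent fresh residuals. In Case II fix one $i\in F$, draw one fresh residual $r_i$ and put $\tilde e_j=r_i+\bar r_j-\bar r_i$. For each new observation $(\mathbf X,Y)$, make such a draw independently and set

$$(8)\qquad \tilde Y=\max_{j\in F}(\hat{\boldsymbol\beta}_j^T\mathbf X+\tilde e_j),\qquad W=\exp(\lambda Y)-\exp(\lambda\tilde Y).$$

The second term of $W$ is omitted when $F$ is empty.

LEMMA 3.6. *Let $s$ and $\delta$ be as in Lemma 3.4. There are constants $C_3,C_4,C_5$ such that the following holds with $\lambda^2=C_3\log H$, $\rho=H^{-C_4}\le1/H$ and $n_2=\lceil p^2H^{C_5}\rceil$. Suppose that the first display of Lemma 3.5 holds for every $j\in F$. Let $1\le m\le2s+1$, and let $\mathbf L$ be a fixed real matrix with at most $k^2(p+1)^2$ rows, which are orthonormal. Then the average of $\mathrm{Re}(W\mathbf L\boldsymbol\zeta^{\otimes m})$ over $n_2$ fresh observations is $\delta$-accurate for $\mathbf L\mathbf T_m$ with probability at least $1-\alpha/\{8k(s+1)\}$.*

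## 4. RELATIONSHIPS WITH OTHER METHODS

### 4.1 Inverse Regression

From Cook (2007) and Cook and Forzani (2008) we take the normal model for the inverse regression and the reduction by leading eigenvectors of its fitted matrix. Standardizing before reduction also follows their approach. We use moments in place of their likelihood, because the index in (4) is hidden.

When $F$ is empty, the expectation of $\hat{\mathbf M}_1$ contains two familiar objects. Its off-diagonal block is proportional to $\mathrm{cov}(\mathbf X,f_Y)$ for the basis function $f_y=\exp(\lambda y)$. Its lower diagonal block is proportional to the principal Hessian matrix of Li (1992) for the response $f_Y$. Reductions of this order estimate a subspace. The higher orders are what identify the individual coefficient vectors within it.

### 4.2 Earlier Estimators for Self-Selection

Cherapanamjeri et al. (2023) used high moments of the response to isolate long coefficient vectors, and an argument by successive removal for identification. Gaitonde and Mossel (2024) conditioned on a large projection of $\mathbf X$ to isolate one regression, and Section 3.3 is a version of that idea. Kalavasis, Mehrotra and Zhou (2025) proved local convergence of a stochastic gradient method from a sufficiently accurate start. For max-affine regression, Ghosh et al. (2022) analyzed alternating minimization under different geometric conditions, starting from a spectral reduction and a random search.

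All of these methods search over the reduced space, at a cost exponential in $k$. Section 3.2 replaces that search.

### 4.3 Implicit Moment Methods

Handling high-order moments by alternating tensor multiplication with projection is due to Liu and Li (2022), who used it to cluster spherical normal mixtures. Diakonikolas and Kane (2024) developed it into a general method. Lemma 3.3 is a version of their construction, proved here for completeness. The random contraction in Lemma 3.4 is the classical device for decomposing a three-way array (Leurgans, Ross and Abel, 1993). The use of imaginary normal noise is the classical integral representation of Hermite polynomials.

Implicit moment methods need estimators of low-rank moment tensors, which model (1) does not directly supply. The new ingredients here are Theorem 2.1, which supplies them with a dimension-free relative error, and the simulated subtraction (8), which exposes components of very small weight.

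## 5. THE DEGREE OF THE POLYNOMIAL

The exponent in Theorem 3.1 depends on $B$ and $\gamma$. Some dependence is unavoidable, even with unlimited computation, because a short coefficient vector is rarely the winner.

PROPOSITION 5.1. *Fix $B\ge2$ and $\gamma=1$, let $p=k$, and let the errors be independent standard normal. For all large $k$, any estimator that attains accuracy $1/2$ with probability at least $3/4$ under every model satisfying (2) needs at least $k^{(1+B^2)/4}/6$ observations.*

## 6. DISCUSSION

Under fixed boundedness and separation constants, the exponential dependence on $k$ in self-selection regression is not intrinsic. The same is true of max-affine regression under (2). Although the forward regression is a maximum, its tilted inverse regression is nearly a normal model of low rank, and that structure is enough for polynomial-time estimation.

The result has limitations. Our exponent is large, and we make no claim about performance at practical sample sizes. Gaitonde and Mossel (2024) need fewer observations as a function of $p$. They also allow general dependence among the errors, whereas we treat only Cases I and II. Whether polynomial time is possible under general dependence, or for nonnormal predictors, is not settled here.

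## APPENDIX A: PROOFS

We will use the following consequences of (3):

$$(9)\qquad \mathrm P(|e_j|\ge x)\le2\exp(-x^2/B^2),\qquad \mathrm E\exp(xe_j)\le2\exp(x^2B^2/4),\qquad |\mathrm Ee_j|\le B.$$

The first holds for $x\ge0$ by Markov's inequality, the second follows from $xe_j\le e_j^2/B^2+x^2B^2/4$, and the third from Jensen's inequality. Jensen's inequality also gives $a\ge\exp(-\lambda B)$. The pairing $\langle\cdot,\cdot\rangle$ of tensors is bilinear, with no complex conjugation.

LEMMA A.1. *Let $\boldsymbol\xi=(0,(\mathbf G+\sqrt{-1}\,\mathbf Z)^T)^T$, with $\mathbf G$ and $\mathbf Z$ independent $N(0,\mathbf I_p)$ vectors. For $\mathbf v\in\mathbb R^{p+1}$ and a real tensor $\mathbf A$ of order $m$ with $\|\mathbf A\|=1$,*

$$\mathrm E(\mathbf v+\boldsymbol\xi/\lambda)^{\otimes m}=\mathbf v^{\otimes m},\qquad \mathrm E|\langle\mathbf A,(\mathbf v+\boldsymbol\xi/\lambda)^{\otimes m}\rangle|^2\le(\|\mathbf v\|^2+2m/\lambda^2)^m .$$

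PROOF. Each random coordinate of $\boldsymbol\xi$ has a uniform phase and an exponential squared modulus with mean 2, and the coordinates are independent. Hence the monomials $\boldsymbol\xi^{\nu}$ in these coordinates are orthogonal, with $\mathrm E|\boldsymbol\xi^\nu|^2=2^{|\nu|}\nu!$. This gives the first claim. It also gives $\mathrm E|\langle\mathbf A_r,\boldsymbol\xi^{\otimes r}\rangle|^2\le2^rr!\|\mathbf A_r\|^2$ for any symmetric tensor $\mathbf A_r$ of order $r$.

Symmetrizing $\mathbf A$ does not change the polynomial and does not increase the norm. Then

$$\langle\mathbf A,(\mathbf v+\boldsymbol\xi/\lambda)^{\otimes m}\rangle=\sum_{r=0}^m\binom mr\lambda^{-r}\langle\mathbf A_r,\boldsymbol\xi^{\otimes r}\rangle,$$

where $\mathbf A_r$ is $\mathbf A$ contracted with $m-r$ copies of $\mathbf v$, so that $\|\mathbf A_r\|\le\|\mathbf v\|^{m-r}$. The terms are orthogonal and $\binom mr r!\le m^r$. The second moment is therefore at most $\sum_r\binom mr(2m/\lambda^2)^r\|\mathbf v\|^{2(m-r)}$. $\square$

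PROOF OF THEOREM 2.1. The expectation in the theorem is real, since changing the sign of $\mathbf Z$ conjugates $\boldsymbol\zeta$. Let

$$W_0=\sum_{j\in U}\exp(\lambda\ell_j),\qquad W_1=\exp(\lambda Y)-\exp(\lambda Y_F).$$

By (4), under $\mathrm P_j$ we have $\boldsymbol\zeta=\mathbf v_j+\boldsymbol\xi/\lambda$. Lemma A.1 thus gives $\mathrm E(W_0\boldsymbol\zeta^{\otimes m})=a\mathbf T_m$.

Put $D_j=\min[1,\max_{i\ne j}\exp\{\lambda(\ell_i-\ell_j)\}]$. We claim that

$$(10)\qquad 0\le W_0-W_1\le\sum_{j\in U}\exp(\lambda\ell_j)D_j .$$

If the maximum in (1) is attained in $F$, then $W_1=0$ and $D_j=1$ for all $j\in U$. Otherwise it is attained at some $l\in U$, and

$$W_0-W_1=\sum_{j\in U\setminus\{l\}}\exp(\lambda\ell_j)+\exp(\lambda Y_F).$$

Here $D_j=1$ for $j\ne l$, and $\exp(\lambda Y_F)\le\exp(\lambda\ell_l)D_l$. This proves (10).

Next we bound $D_j$ under $\mathrm P_j$. By (2) and (4), for $i\ne j$,

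$$\ell_i-\ell_j\le-\lambda\gamma+(\boldsymbol\beta_i-\boldsymbol\beta_j)^T\mathbf G+e_i-e_j .$$

Let $c=\gamma^2/(288B^2)$. The normal term has variance at most $4B^2$, so it exceeds $\lambda\gamma/6$ with probability at most $\exp(-c\lambda^2)$.

In Case II, $e_i-e_j\le2B\le\lambda\gamma/3$. In Case I, the distribution of $e_i$ is unchanged by the tilt. Also $\mathrm P_j(e_j\le-x)\le\mathrm P(e_j\le-x)$, because an increasing and a decreasing function of $e_j$ have nonpositive covariance. By (9), each of $e_i$ and $-e_j$ then exceeds $\lambda\gamma/6$ with $\mathrm P_j$-probability at most $2\exp(-c\lambda^2)$.

In both cases $\mathrm P_j(\ell_i-\ell_j>-\lambda\gamma/2)\le5\exp(-c\lambda^2)$. Therefore

$$\mathrm E_jD_j^2\le5(k-1)\exp(-c\lambda^2)+\exp(-\gamma\lambda^2)\le6k\exp(-c\lambda^2).$$

For a real unit tensor $\mathbf A$, Lemma A.1 and $\lambda^2\ge2m$ give $\mathrm E_j|\langle\mathbf A,\boldsymbol\zeta^{\otimes m}\rangle|^2\le R^{2m}$. By (10) and the Cauchy–Schwarz inequality,

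$$|\mathrm E\{(W_0-W_1)\langle\mathbf A,\boldsymbol\zeta^{\otimes m}\rangle\}|\le\sum_{j\in U}a_j\mathrm E_j\{D_j|\langle\mathbf A,\boldsymbol\zeta^{\otimes m}\rangle|\}\le a\sqrt{6k}\,R^m\exp(-c\lambda^2/2).$$

Taking the supremum over $\mathbf A$ completes the proof. $\square$

PROOF OF LEMMA 3.3. The matrix $\mathbf M_h$ is positive semidefinite with rank at most $k$. By Weyl's inequality, every discarded eigenvalue of $\hat{\mathbf M}_h/a$ is at most $\delta$. Thus $\mathbf y^T\mathbf M_h\mathbf y\le2\delta$ for every unit vector $\mathbf y$ orthogonal to the columns of $\mathbf V_h$. Since $\mathbf M_h$ dominates each of its summands,

$$\pi_j\|(\mathbf I-\mathbf V_h\mathbf V_h^T)\mathbf L_h\mathbf v_j^{\otimes h}\|^2\le2\delta,\qquad j\in U.$$

Let $\varepsilon_{jh}=\|\mathbf v_j\|^{2h}-\|\mathbf Q_h\mathbf v_j^{\otimes h}\|^2$. This is the squared distance from $\mathbf v_j^{\otimes h}$ to the row space of $\mathbf Q_h$. We have $\varepsilon_{j0}=0$ and, by Pythagoras' theorem,

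$$\varepsilon_{jh}=\|\mathbf v_j\|^2\varepsilon_{j,h-1}+\|(\mathbf I-\mathbf V_h\mathbf V_h^T)\mathbf L_h\mathbf v_j^{\otimes h}\|^2 .$$

It follows that $\sum_j\pi_j\varepsilon_{js}\le2ks\delta R^{2s}$.

Let $\boldsymbol\Pi=\mathbf Q_s^T\mathbf Q_s$. Since $\mathbf Q_s^T$ is an isometry, $\tilde{\mathbf N}$ is within $\delta$ of $(\boldsymbol\Pi\otimes\boldsymbol\Pi\otimes\mathbf I)\mathbf T_{2s+1}$. For any $\mathbf x$ we have $\|\boldsymbol\Pi\mathbf x\otimes\boldsymbol\Pi\mathbf x-\mathbf x\otimes\mathbf x\|\le2\|\mathbf x\|\|\mathbf x-\boldsymbol\Pi\mathbf x\|$. Hence the projected tensor differs from $\mathbf T_{2s+1}$ by at most

$$2R^{s+1}\sum_j\pi_j\varepsilon_{js}^{1/2}\le2R^{s+1}\Big(\sum_j\pi_j\varepsilon_{js}\Big)^{1/2}\le2R^{2s+1}(2ks\delta)^{1/2}.\qquad\square$$

PROOF OF LEMMA 3.4. All indices in this proof range over $U$. Put

$$\omega_j=\pi_j\|\mathbf v_j\|^{2s},\qquad \omega=\max_j\omega_j\ge1/k,\qquad \mathbf u_j=(\mathbf v_j/\|\mathbf v_j\|)^{\otimes s},$$

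so that $\mathbf T_{2s+1}=\sum_j\omega_j\mathbf u_j\otimes\mathbf u_j\otimes\mathbf v_j$.

*Near orthogonality.* Adding the separation conditions for $(i,j)$ and $(j,i)$ gives $\|\boldsymbol\beta_i-\boldsymbol\beta_j\|^2\ge2\gamma$. By Lagrange's identity,

$$\|\mathbf v_i\|^2\|\mathbf v_j\|^2-(\mathbf v_i^T\mathbf v_j)^2\ge\|\boldsymbol\beta_i-\boldsymbol\beta_j\|^2\ge2\gamma .$$

So $\mathbf v_i$ is at distance at least $\sqrt\gamma/R$ from the span of $\mathbf v_j$, and $|\mathbf u_i^T\mathbf u_j|\le\exp(-s\gamma/R^4)$.

The Gram matrix of the $\mathbf u_j$ is thus within $\psi=k\exp(-s\gamma/R^4)$ of the identity in operator norm. When $\psi<1$, the polar decomposition gives orthonormal vectors $\mathbf o_j$ with $\|\mathbf o_j-\mathbf u_j\|\le\psi$. By Lemma 3.3,

$$\tilde{\mathbf N}=\sum_j\omega_j\mathbf o_j\otimes\mathbf o_j\otimes\mathbf v_j+\mathbf E,\qquad \|\mathbf E\|\le\eta\omega,$$

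where

$$\eta=2kR\psi+k\{\delta+2R^{2s+1}(2ks\delta)^{1/2}\}.$$

Let $t=H^{-4}$, and let $\eta_0\le1/4$ be a small constant to be fixed below. Choose first $C_1$ and then $C_2$ so that $\eta\le\eta_0t^6$. This also ensures $\psi<1$.

*The random contraction.* Let $x_j=\omega_j\mathbf g^T\mathbf v_j$, and let $\mathbf E(\mathbf g)$ be the contraction of the last index of $\mathbf E$ with $\mathbf g$. The expected value of $\|\mathbf E(\mathbf g)\|^2$ is $\|\mathbf E\|^2$. Consider the inequalities

$$|x_i-x_j|\ge t(\sqrt\gamma/R)\max(\omega_i,\omega_j)\quad(i\ne j),$$

$$t\le|\mathbf g^T\mathbf v_j|\le R/t,\qquad \|\mathbf E(\mathbf g)\|\le\iota:=\eta\omega/t .$$

A standard normal variable lies in $[-t,t]$ with probability at most $t$. By this fact and Markov's inequality, each single inequality fails with probability at most $t$. All of them therefore hold except with probability $2k^2t\le\alpha/(8k)$. Assume that they hold.

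The contraction of $\tilde{\mathbf N}$ with $\mathbf g$ is $\mathbf A+\mathbf E(\mathbf g)$, where $\mathbf A=\sum_jx_j\mathbf o_j\mathbf o_j^T$. The unit vector $\tilde{\mathbf q}=\mathbf Q_s^T\mathbf q$ is an eigenvector of this matrix for an eigenvalue $\hat x$ of largest absolute value. We have $\max_j|x_j|\ge t\omega$ and $\iota\le t\omega/4$. Hence $\hat x$ lies within $\iota$ of some $x_j$ with $|x_j|\ge t\omega/2$. For this index, $\omega_j\ge t^2\omega/(2R)$.

Every other eigenvalue of $\mathbf A$, including zero, is separated from $x_j$ by at least

$$\kappa=t\sqrt\gamma\,\omega_j/R\ge t^3\sqrt\gamma\,\omega/(2R^2).$$

For small $\eta_0$ we have $\iota\le\kappa/2$. Since $\|(\mathbf A-\hat x\mathbf I)\tilde{\mathbf q}\|\le\iota$, the component of $\tilde{\mathbf q}$ orthogonal to $\mathbf o_j$ has norm

$$\theta\le2\iota/\kappa\le4R^2\eta_0t^2/\sqrt\gamma .$$

*The output.* The vector $\mathbf c=(c_0,\dots,c_p)^T/a$ is the contraction of the first two indices of $\tilde{\mathbf N}$ with $\tilde{\mathbf q}$. Thus $\|\mathbf c-\omega_j\mathbf v_j\|\le(\eta+2R\theta^2)\omega$, and

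$$\|\mathbf c/\omega_j-\mathbf v_j\|\le2R(\eta+2R\theta^2)/t^2\le C\eta_0,$$

where $C$ does not depend on $\eta_0$. The first coordinate of $\mathbf v_j$ is 1, so (6) gives $\|\mathbf b-\boldsymbol\beta_j\|\le(1+B)C\eta_0/(1-C\eta_0)$. This is at most $\gamma/(4B)$ once $\eta_0$ is small enough. $\square$

PROOF OF LEMMA 3.5. For $l\ne j$, (2) gives $(\boldsymbol\beta_j-\boldsymbol\beta_l)^T\mathbf b\ge\gamma-2B\gamma/(4B)=\gamma/2$. In particular $\mathbf b\ne0$. Since $\|\mathbf b\|\le2B$,

$$(11)\qquad (\boldsymbol\beta_j-\boldsymbol\beta_l)^T\mathbf d\ge\gamma/(4B).$$

All expectations below refer to a retained observation. Write $\mathbf X=\tau\mathbf d+\mathbf G'$ as in (7). Then

$$\ell_l-\ell_j\le-\tau\gamma/(4B)+\{(\boldsymbol\beta_l-\boldsymbol\beta_j)^T\mathbf G'+e_l-e_j\}.$$

By (9) and a union bound, the term in braces exceeds $x\ge0$ with probability at most $5\exp\{-x^2/(72B^2)\}$. Integrating this tail and using $0\le Y-\ell_j\le\sum_{l\ne j}(\ell_l-\ell_j)_+$, we obtain

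$$(12)\qquad \|Y-\ell_j\|_4\le Ck\exp(-\tau^2/C)\le\rho/4 .$$

The last step holds for large $C_0$, because $k\le H\le1/\rho$.

Now $\mathrm E(\ell_j\mathbf G')=\mathbf S\boldsymbol\beta_j$, and $\mathbf I/2\le\mathbf S\le\mathbf I$. Applying Cauchy–Schwarz in each direction shows that the bias of $\hat{\boldsymbol\beta}_j$ has norm at most $2\|Y-\ell_j\|_2\le\rho/2$. One summand has second moment at most $Cp\|Y\|_4^2\le Cp(1+\tau)^2$. For large $C_0$, Chebyshev's inequality gives $\|\hat{\boldsymbol\beta}_j-\boldsymbol\beta_j\|\le\rho$ except with probability $\alpha/(16k)$.

Condition on such a $\hat{\boldsymbol\beta}_j$. We have $r_j-e_j=(\boldsymbol\beta_j-\hat{\boldsymbol\beta}_j)^T\mathbf X+(Y-\ell_j)$, so by (12)

$$\|r_j-e_j\|_4\le\rho(\tau+3)\le C\sqrt\rho .$$

In particular $\mathrm Er_j^2\le C$. Chebyshev's inequality then gives the bound on $\bar r_j$, except with probability $\alpha/(16k)$.

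Finally, for $x\ge0$,

$$\exp(xr_j)\le\sum_{l=1}^k\exp[x\{(\boldsymbol\beta_l-\hat{\boldsymbol\beta}_j)^T\mathbf X+e_l\}].$$

By (11), each normal variable $(\boldsymbol\beta_l-\hat{\boldsymbol\beta}_j)^T\mathbf X$ has mean at most $\tau\rho\le C$. Its variance is at most $9B^2$, and it is independent of $e_l$. The exponential moment bound follows from (9). $\square$

PROOF OF LEMMA 3.6. Choose $C_3$ so that $\lambda\ge6B/\gamma$, $\lambda^2\ge4(2s+1)$, and the bound in Theorem 2.1 is at most $\delta/3$ for all $m\le2s+1$. This is possible because $R^{2s+1}$ and $1/\delta$ are bounded by fixed powers of $H$.

Under the sampling distribution, $\boldsymbol\zeta$ has the form in Lemma A.1 with $\mathbf v=(1,0,\dots,0)^T$. Applying that lemma to $\mathbf A\otimes\mathbf A$ gives, for every real unit tensor $\mathbf A$,

$$(13)\qquad \mathrm E|\langle\mathbf A,\boldsymbol\zeta^{\otimes m}\rangle|^4\le(1+4m/\lambda^2)^{2m}\le4^m .$$

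Suppose that $F$ is nonempty. In Case I, let $e_j^*$ be the $j$th error of the retained observation that produced $\tilde e_j$. In Case II, let $e_j^*$ be the $j$th error of the single retained observation that produced $r_i$. In either case $(e_j^*)_{j\in F}$ has the same distribution as $(e_j)_{j\in F}$ and is independent of $(\mathbf X,\mathbf Z)$. Therefore

$$Y^*=\max_{j\in F}(\boldsymbol\beta_j^T\mathbf X+e_j^*)$$

has the same joint distribution with $(\mathbf X,\mathbf Z)$ as $Y_F$.

Lemma 3.5 gives $\|\tilde e_j-e_j^*\|_4\le C\sqrt\rho$. In Case II this uses $e_j^*-e_i^*=\mathrm Ee_j-\mathrm Ee_i$. Consequently $\|\tilde Y-Y^*\|_4\le Ck\sqrt\rho$.

Bounding the exponential of a maximum by a sum, and using (9) and Lemma 3.5, shows that $\exp(\lambda Y)$, $\exp(\lambda Y^*)$ and $\exp(\lambda\tilde Y)$ all have $L^4$ norm at most $H^C$. This exponent depends on $C_3$ but not on $\rho$. By the mean value theorem and Hölder's inequality,

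$$\|\exp(\lambda\tilde Y)-\exp(\lambda Y^*)\|_2\le\lambda\|\tilde Y-Y^*\|_4\,\|\exp(\lambda\tilde Y)+\exp(\lambda Y^*)\|_4\le H^C\sqrt\rho .$$

Combining this with (13) and $a\ge\exp(-\lambda B)$, and taking the supremum over $\mathbf A$, gives

$$a^{-1}\big\|\mathrm E[\{\exp(\lambda\tilde Y)-\exp(\lambda Y^*)\}\boldsymbol\zeta^{\otimes m}]\big\|\le H^C\sqrt\rho,$$

with $C$ again independent of $\rho$. Choose $C_4\ge1$ to make this at most $\delta/3$. When $F$ is empty this term is absent. Since $\mathbf L$ is a contraction, the bias of the estimator, divided by $a$, is at most $2\delta/3$.

Each row of $\mathbf L$ is a unit tensor. By (13) and Cauchy–Schwarz,

$$a^{-2}\,\mathrm E\|W\mathbf L\boldsymbol\zeta^{\otimes m}\|^2\le a^{-2}k^2(p+1)^2\,2^m\|W\|_4^2\le p^2H^C .$$

For large $C_5$, Chebyshev's inequality bounds the sampling error, divided by $a$, by $\delta/3$ with the stated probability. $\square$

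PROOF OF THEOREM 3.1. The parameters are chosen in the order $s,\delta,\lambda,\rho,\tau,n_1,n_2$, and each depends only on its predecessors and the inputs.

Suppose that all earlier rounds have succeeded, so that the first display of Lemma 3.5 holds for each $j\in F$. Every estimate uses fresh data. Conditionally on the past, Lemma 3.6 therefore applies with $\mathbf L=\mathbf L_h\otimes\mathbf L_h$ for $h\le s$, and with $\mathbf L=\mathbf Q_s\otimes\mathbf Q_s\otimes\mathbf I$. All $s+1$ estimates are $\delta$-accurate except with probability $\alpha/(8k)$.

Lemma 3.4 then gives a vector near $\boldsymbol\beta_j$ for a new index $j\in U$, and Lemma 3.5 refines it to accuracy $\rho\le\epsilon$. Each of these two steps fails with probability at most $\alpha/(8k)$. All $k$ rounds succeed except with probability $3\alpha/8$.

A retained observation costs $\sqrt2\exp(\tau^2)\le H^C$ observations on average, whatever the direction $\mathbf d$. The expected total number of observations is thus at most $p^2H^C$. Stopping at $2/\alpha$ times this bound adds at most $\alpha/2$ to the failure probability.

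By (5), processing one observation takes at most $p^2H^C$ operations. There are $k(s+1)$ eigendecompositions, each of order at most $k(p+1)$. The total is at most $p^4H^C$ operations. $\square$

PROOF OF COROLLARY 3.2. Let $n$ be the sample size in Theorem 3.1 for constants $(2B,\gamma/2)$, accuracy $\epsilon/2$ and failure probability $\alpha/2$. Compute the sample mean $\hat{\boldsymbol\mu}$ and sample covariance $\hat{\boldsymbol\Sigma}$ from $n_0$ separate observations, and put

$$\vartheta=\|\boldsymbol\Sigma^{-1/2}\hat{\boldsymbol\Sigma}\boldsymbol\Sigma^{-1/2}-\mathbf I\|^2+\|\boldsymbol\Sigma^{-1/2}(\hat{\boldsymbol\mu}-\boldsymbol\mu)\|^2 .$$

Then $\mathrm E\vartheta\le Cp^2/n_0$. For any small constant $c$, taking $n_0$ of order $p^2n/\alpha^3$ ensures $\vartheta\le c\alpha^2/n$ with probability at least $1-\alpha/4$. Condition on a preliminary sample for which this holds.

In terms of $\mathbf X'=\hat{\boldsymbol\Sigma}^{-1/2}(\mathbf X-\hat{\boldsymbol\mu})$, the model has coefficients $\hat{\boldsymbol\Sigma}^{1/2}\boldsymbol\beta_j$ and errors $e_j+\boldsymbol\beta_j^T(\hat{\boldsymbol\mu}-\boldsymbol\mu)$. For small $c$ these satisfy (2) and (3) with constants $(2B,\gamma/2)$, and the case is unchanged.

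The Kullback–Leibler divergence of the law of $\mathbf X'$ from $N(0,\mathbf I)$ is at most $C\vartheta$. By Pinsker's inequality, for small $c$, the $n$ transformed observations are within total variation distance $\alpha/4$ of a sample with standard normal predictors and the same conditional law of the response. Apply Theorem 3.1 and multiply its outputs by $\hat{\boldsymbol\Sigma}^{-1/2}$. The accuracy follows because $\boldsymbol\Sigma^{1/2}\hat{\boldsymbol\Sigma}^{-1/2}$ has operator norm at most 2. The preliminary step costs $O(n_0p^2)$ operations. $\square$

PROOF OF PROPOSITION 5.1. Consider two models with $\ell_j=BX_j+e_j$ for $j\ge2$, and with $\ell_1=X_1+e_1$ in one and $\ell_1=-X_1+e_1$ in the other. Both satisfy (2) and (3). No output has accuracy $1/2$ for both.

Generate the two models from the same predictors and errors, and let $x^2=(1+B^2)\log k$ with $x>0$. The responses agree unless one of the two versions of $\ell_1$ exceeds $x$, or $\max_{j\ge2}\ell_j<x$. With $\Phi$ the standard normal distribution function, this has probability at most

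$$2\exp(-x^2/4)+\Phi(\sqrt{\log k})^{k-1}.$$

The second term is at most $\exp\{-c(k/\log k)^{1/2}\}$ for an absolute constant $c>0$. For large $k$ the sum is therefore at most $3k^{-(1+B^2)/4}$.

Samples of size $n$ from the two models are thus within total variation distance $3nk^{-(1+B^2)/4}$. Success with probability $3/4$ under both requires this distance to be at least $1/2$. $\square$

## APPENDIX B: ALGORITHM

Choose $s,\delta,\lambda,\rho,\tau,n_1,n_2$ as in Lemmas 3.4–3.6. Start with an empty list of fitted regressions and repeat the following steps $k$ times. Every average uses fresh observations, each with its own $\mathbf Z$ and its own weight $W$ from (8).

1. For $h=1,\dots,s$, compute $\mathbf z_{h-1}$ from (5) for each of $n_2$ observations. Let $\hat{\mathbf M}_h$ be the average of
$$\mathrm{Re}\{W(\mathbf z_{h-1}\otimes\boldsymbol\zeta)(\mathbf z_{h-1}\otimes\boldsymbol\zeta)^T\},$$
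where the transpose is taken without conjugation. Compute $\mathbf V_h$ from its leading eigenvectors.
2. Let $\hat{\mathbf N}$ be the average of $\mathrm{Re}(W\mathbf z_s\otimes\mathbf z_s\otimes\boldsymbol\zeta)$ over $n_2$ observations.
3. Draw $\mathbf g$ and compute $\mathbf b$ from (6).
4. Compute the local fit and mean residual of Section 3.3. Add them to the list, together with the direction $\mathbf d$ needed to generate later residuals.

Return the $k$ local fits. Report failure if a division by zero occurs or if the limit on observations in the proof of Theorem 3.1 is reached.
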